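\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,enumerate,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\BC}{\mathbf{C}}
\newcommand{\BG}{\mathbf{G}}
\newcommand{\BH}{\mathbf{H}}
\newcommand{\BT}{\mathbf{T}}
\newcommand{\BU}{\mathbf{U}}
\newcommand{\BP}{\mathbf{P}}
\newcommand{\BDelta}{\mathbf{\Delta}}
\newcommand{\BPsi}{\mathbf{\Psi}}
\newcommand{\Bx}{\mathbf{x}}
\newcommand{\By}{\mathbf{y}}
\newcommand{\Bz}{\mathbf{z}}
\newcommand{\Bu}{\mathbf{u}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\DE}{\mathbb{E}}
\newcommand{\DP}{\mathbb{P}}
\newcommand{\DR}{\mathbb{R}}
\newcommand{\DZ}{\mathbb{Z}}
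\newcommand{\ee}{\mathrm{e}}
\newcommand{\dS}{\mathrm{d}_{\mathrm{S}}}
\newcommand{\Hone}{\textup{\textbf{(H1)}}}
\newcommand{\Htwo}{\textup{\textbf{(H2)}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[Multi-particle localization with long-range interaction]
{Low-energy localization in the multi-particle Anderson model with Coulomb
and other long-range interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove exponential and strong dynamical localization near the bottom of the
spectrum for any fixed number of interacting particles in an i.i.d.\ potential
on $\DZ^d$. If the single-site law is H\"older continuous, the pair interaction
may have any sign and strength and may decay like any negative power of the
distance, or even somewhat more slowly. In particular the Coulomb interaction is
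allowed. For log-H\"older laws we treat stretched-exponentially decaying
interactions, with a log-H\"older exponent linear in the number of particles. In
both cases the eigenfunction correlators decay in the symmetrized distance. At
strong disorder the results hold on the whole spectrum.
\end{abstract}
\maketitle

\section{Introduction}

A system of $N$ interacting quantum particles in a common random environment on
$\DZ^d$ is described by the Hamiltonian
\begin{equation}\label{eq:H}
\BH^{(N)}(\omega)=-\BDelta+\sum_{j=1}^NV(x_j,\omega)+\BU(\Bx),\qquad
\BU(\Bx)=\sum_{i<j}\Phi(x_i-x_j),
\end{equation}
on $\ell^2(\DZ^{Nd})$. Here $V$ is an i.i.d.\ random field and $\Phi$ is a pair
potential. We ask how fast $\Phi$ has to decay for Anderson localization to hold.

For interactions of finite range, localization at strong disorder is due to
Chulaevsky and Suhov \cite{CS09a,CS09b}, who used multi-scale analysis (MSA), and
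to Aizenman and Warzel \cite{AW09}, who used fractional moments. Klein and Nguyen
\cite{KN13} sharpened the MSA bounds. Ekanga \cite{E12} proved localization near
the bottom of the spectrum for a non-negative interaction of finite range and a
log-H\"older continuous law. Interactions decaying like $\ee^{-|z|^\kappa}$ are
treated in \cite{CS17,C14a,C14b}. For slower decay, the closest result is that of
Fauser and Warzel \cite{FW15}, set in the continuum and for laws with a bounded
density. They allow $|\Phi(z)|\le C|z|^{-a}$ provided that $a>48dN-8d$, obtain
sub-exponential decay, and point out that larger particle numbers are left open.
We know of no earlier result for the Coulomb interaction, even for two particles.

A second issue is the distance in which decay is measured. The bounds of
\cite{AW09,KN13,FW15} use the Hausdorff distance between the sets of occupied
sites. For $N\ge3$ this does not control transitions such as $(x,x,y)\to(x,y,y)$.
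Bounds in the symmetrized distance, which does control them, were obtained in
\cite{CS17,C14a} under a condition on the conditional law of the sample mean,
verified there for certain smooth densities; see also \cite{BM20}.

In this paper we remove the relation between $a$ and $N$ for the lattice model.
Theorem~\ref{thm:edge} identifies the bottom of the spectrum for interactions of
any sign. Theorems~\ref{thm:exp} and~\ref{thm:dyn} give exponential and strong
dynamical localization near it, for every $N$, every $a>0$ and every H\"older
continuous law. They also cover the setting of \cite{E12} under weaker
hypotheses, and the correlator bounds are in the symmetrized distance.
Theorem~\ref{thm:strong} is the counterpart at strong disorder.

The main difficulty is that two groups of particles at distance $R$ are coupled
with a strength $R^{-a}$, far larger than the Green functions to be estimated.
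We keep this coupling and regard one group as a finite-dimensional \emph{bath}
attached to the other. The coupling is negligible on length scales of order
$\ln R$, and we restart the MSA from that scale with the bath attached. Further
splittings create further baths, so the induction runs over nested families of
them. Two other ingredients are an eigenvalue concentration bound that needs no
monotonicity in the individual random variables (Theorem~\ref{thm:Wegner}), and a
lower bound by the kinetic energy of the centre of mass (Lemma~\ref{lem:cm}).

The framework comes from earlier work. The induction on the number of particles
and the division into fully and partially interactive cubes are from
\cite{CS09b,AW09}. Allowing a growing number of bad sub-cubes is an idea of
\cite{GK01}, and Lemma~\ref{lem:descent} is a variant of the radial descent
argument in \cite{CS14}. The geometry in Corollary~\ref{cor:two} is Chulaevsky's
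weak separability (see \cite{CS17}). Lemma~\ref{lem:cm} is a lattice analogue of
the parabolicity of the lowest band proved in \cite{KW06}. The final passage to
localization follows \cite{DK89,GK01}.

Section~\ref{sec:model} states the results. Section~\ref{sec:scheme} introduces
baths and gives the concentration and initial scale estimates.
Section~\ref{sec:induction} contains the induction, and Section~\ref{sec:proofs}
derives the main theorems from it. Two proofs are placed in the Appendix.

\section{The model and the main results}\label{sec:model}

\subsection{Basic notations}
Fix $d\ge1$ and $N\ge2$. For $1\le n\le N$, a configuration is a point
$\Bx=(x_1,\dots,x_n)\in(\DZ^d)^n$. We write $|\cdot|$ for the max-norm, and
$\Bx\sim\By$ for nearest neighbours in $\DZ^{nd}$. The Laplacian is
$(\BDelta\BPsi)(\Bx)=\sum_{\By\sim\Bx}(\BPsi(\By)-\BPsi(\Bx))$, and $\BH^{(n)}$ is
given by \eqref{eq:H} with $n$ in place of $N$. Put
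\[
\BH_0^{(n)}=-\BDelta+\BU,\qquad E_0^{(n)}=\inf\sigma(\BH_0^{(n)}),\qquad
\dS(\Bx,\By)=\min_{\pi}\max_j|x_j-y_{\pi(j)}|,
\]
where $\pi$ runs over the permutations of $\{1,\dots,n\}$. We call $\dS$ the
symmetrized distance. Constants $C,c>0$, and the meaning of ``large'', depend only
on the model and on parameters fixed earlier.

\subsection{Assumptions}
The function $\Phi\colon\DZ^d\to\DR$ is even. The variables $V(x)$ are i.i.d.\
with a law $\mu$ such that $\inf\supp\mu=0$. No moment condition is imposed. Let
\[
s(\varepsilon)=\sup_{t\in\DR}\mu([t,t+\varepsilon]).
\]
We assume one of the following two conditions.

\medskip\noindent
\Hone\ \textbf{H\"older law, slowly decaying interaction.} For some $a>0$ and
$b,\kappa\in(0,1]$,
\[
s(\varepsilon)\le C\varepsilon^b,\qquad
|\Phi(z)|\le C\exp\bigl(-a[\ln(1+|z|)]^\kappa\bigr).
\]

\noindent
\Htwo\ \textbf{Log-H\"older law, rapidly decaying interaction.} For some $a>0$,
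$\kappa\in(0,1]$ and $A>(4/\kappa+2)Nd+2d$,
\[
s(\varepsilon)\le C|\ln\varepsilon|^{-A}\quad(\varepsilon<1/2),\qquad
|\Phi(z)|\le C\ee^{-a|z|^\kappa}.
\]

\begin{remark}
For $\kappa=1$, condition \Hone\ reads $|\Phi(z)|\le C(1+|z|)^{-a}$ with an
arbitrary $a>0$. For $\kappa<1$ it allows decay slower than every power. For an
interaction of finite range, \Htwo\ requires $A>(6N+2)d$. In the present notation,
\cite{E12} requires $A>18(4^N+1)Nd$ and $\Phi\ge0$.
\end{remark}

Under \Hone, a \emph{rate} is a function
\[
h(L)=\exp\bigl(\zeta(\ln L)^\gamma\bigr),\qquad \zeta,\gamma\in(0,1],
\]
where we require $\gamma=1$ if $\kappa=1$. Thus for power-law interactions the
rates are the powers $L^\zeta$. Every rate grows faster than all powers of $\ln L$.

\subsection{Statement of the results}

\begin{theorem}[The lower spectral edge]\label{thm:edge}
Assume \Hone\ or \Htwo, and let $n\le N$. There is $c>0$ such that almost surely
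\[
[E_0^{(n)},E_0^{(n)}+c]\subset\sigma(\BH^{(n)}(\omega))\subset[E_0^{(n)},\infty).
\]
If $\Phi\ge0$, then $E_0^{(n)}=0$.
\end{theorem}

\begin{theorem}[Exponential localization]\label{thm:exp}
Assume \Hone\ or \Htwo. There are $E^*>E_0^{(N)}$ and $m_*>0$ such that, almost
surely, $\BH^{(N)}(\omega)$ has pure point spectrum in $I=[E_0^{(N)},E^*]$, and
each eigenfunction $\BPsi$ with eigenvalue in $I$ satisfies
$|\BPsi(\Bx)|\le C_{\BPsi,\omega}\,\ee^{-m_*|\Bx|}$.
\end{theorem}

Let $\BP_I$ be the spectral projection of $\BH^{(N)}$ on $I$. The eigenfunction
correlator is
\[
Q_I(\Bx,\By)=\sup_{\|f\|_\infty\le1}
\bigl|\langle\delta_\Bx,f(\BH^{(N)})\BP_I\delta_\By\rangle\bigr|,
\]
where the supremum is over Borel functions.

\begin{theorem}[Strong dynamical localization]\label{thm:dyn}
Let $I$ be the interval of Theorem~\ref{thm:exp}.
\begin{enumerate}[\rm(i)]
\item Under \Hone\ there is a rate $h$ with
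$\DE\,Q_I(\Bx,\By)\le C\ee^{-h(1+\dS(\Bx,\By))}$ for all $\Bx,\By$. For power-law
interactions this gives $\DE\,Q_I(\Bx,\By)\le C\exp(-\dS(\Bx,\By)^\zeta)$ with
some $\zeta>0$.
\item Under \Htwo, $\DE\,Q_I(\Bx,\By)\le C(1+\dS(\Bx,\By))^{-p}$ with
$p=A/2-(2N+1)d>Nd$.
\end{enumerate}
Consequently, if $\mathbf X$ is the position operator and
$\mathbf K\subset\DZ^{Nd}$ is finite, then
\begin{equation}\label{eq:moments}
\DE\sup_{\|f\|_\infty\le1}\bigl\||\mathbf X|^{t/2}f(\BH^{(N)})\BP_I
\mathbf 1_{\mathbf K}\bigr\|_{HS}^2<\infty
\end{equation}
for all $t>0$ under \Hone, and for $0<t<p-Nd$ under \Htwo.
\end{theorem}

\begin{theorem}[Strong disorder]\label{thm:strong}
Assume \Hone\ or \Htwo, and replace $V$ by $gV$. For all sufficiently large $g$,
the conclusions of Theorems~\ref{thm:exp} and~\ref{thm:dyn} hold with
$I=[E_0^{(N)},\infty)$.
\end{theorem}

\begin{remark}
One would like a single theorem for every non-degenerate $\mu$ and every $\Phi$
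tending to zero. We do not prove this. Our argument does not cover logarithmic
decay of $\Phi$, log-H\"older laws combined with power-law interactions, or laws
with atoms. For one particle, the case of atoms was settled in \cite{LLZ26}.
\end{remark}

\section{The $N$-particle MSA scheme}\label{sec:scheme}

\subsection{Cubes, baths and tameness}
Let $\Lambda_L(u)=\{x\in\DZ^d:|x-u|\le L\}$. The $n$-particle cube of size $L$
centred at $\Bu$ is $\BC=\BC_L(\Bu)=\prod_j\Lambda_L(u_j)$. Its projection and its
boundary are
\[
\Pi\BC=\bigcup_j\Lambda_L(u_j),\qquad
\partial\BC=\{(\Bz,\Bz'):\Bz\in\BC,\ \Bz'\notin\BC,\ \Bz\sim\Bz'\}.
\]
We use the constants
\[
\Gamma_L=2Nd(3L)^{Nd},\qquad Y=36(N^N+1).
\]
Note that $|\BC|\le(3L)^{Nd}$ and $2|\partial\BC|\le\Gamma_L$ for $L\ge1$. The
restriction of the matrix $\BH^{(n)}$ to $\BC$ is denoted by $\BH_\BC$. Since
$V\ge0$, we have $\BH_\BC\ge E_0^{(n)}$. Testing $\BH_0^{(n'+n'')}$ on products of
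finitely supported functions translated far apart gives
\begin{equation}\label{eq:subadd}
E_0^{(n'+n'')}\le E_0^{(n')}+E_0^{(n'')}.
\end{equation}

\begin{definition}[bath]
A \emph{bath} on $\BC$ is a Hilbert space $\CH$ of finite dimension $D$, together
with non-random self-adjoint operators $B(\Bx)$, $\Bx\in\BC$, on $\CH$. The
associated operator on $\ell^2(\BC)\otimes\CH$ is
\[
\BT_\BC=(\BH_\BC-E_0^{(n)})\otimes1+\bigoplus_{\Bx\in\BC}B(\Bx).
\]
Sub-cubes inherit the bath. A cube \emph{without bath} has $D=1$ and $B=0$.
\end{definition}

From now on energies are measured from $E_0^{(n)}$. Put
$\BG_\BC(E)=(\BT_\BC-E)^{-1}$, with $\|\BG_\BC(E)\|=\infty$ if
$E\in\sigma(\BT_\BC)$. Its blocks $\BG_\BC(\Bx,\By;E)$ are operators on $\CH$.
Suppose that $E\notin\sigma(\BT_\BC)$ and that an $\CH$-valued function $\BPsi$
solves the finite-difference equation $\BT\BPsi=E\BPsi$ at all points of $\BC$.
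Then
\begin{equation}\label{eq:Poisson}
\BPsi(\Bu)=\sum_{(\Bz,\Bz')\in\partial\BC}\BG_\BC(\Bu,\Bz;E)\BPsi(\Bz').
\end{equation}
The next definition involves an energy threshold $\eta\in(0,\infty]$, which we
omit from the notation.

\begin{definition}[regular, tame]
The cube $\BC=\BC_L(\Bu)$ is \emph{$(E,m)$-regular} if $E\notin\sigma(\BT_\BC)$ and
\[
\sum_{(\Bz,\Bz')\in\partial\BC}\|\BG_\BC(\Bu,\Bz;E)\|\le\ee^{-m(L+1)}.
\]
Otherwise it is \emph{$(E,m)$-singular}. It is \emph{$(m,\lambda)$-tame} if it is
$(E,m)$-regular at every real $E\le\eta$ for which $\|\BG_\BC(E)\|\le\ee^\lambda$.
\end{definition}

Tameness is preserved when $m$, $\lambda$ or $\eta$ decreases. It is a
semi-algebraic, hence measurable, condition on the values of $V$ in $\Pi\BC$. The
following deterministic lemma is proved in the Appendix.

\begin{lemma}\label{lem:descent}
Let $1\le\ell<L$, $\rho\ge\ell+1$, $0<m\le1$ and $\lambda\ge\ln\Gamma_L$. Let
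$\BC=\BC_L(\Bu)$ satisfy $\|\BG_\BC(E)\|\le\ee^\lambda$. Suppose that the centres
of its $(E,m)$-singular sub-cubes of size $\ell$ are covered by $M$ cubes of size
$\rho$. Then $\BC$ is $(E,m')$-regular, where
\[
m'=m-6(M+1)(\lambda+m\rho)/L.
\]
\end{lemma}

\subsection{Eigenvalue concentration bounds}

\begin{theorem}\label{thm:Wegner}
Let $\Lambda\subset\DZ^d$ be finite and let
$X=X_0+\sum_{z\in\Lambda}V(z)P_z$, where $X_0$ and the $P_z$ are non-random
Hermitian matrices of order $k$. If $\sum_zP_z\ge1$ or $\sum_zP_z\le-1$, then
\[
\DP\{\dist(0,\sigma(X))\le\varepsilon\}\le|\Lambda|\,k\,s(4|\Lambda|k\varepsilon)
\qquad(\varepsilon>0).
\]
\end{theorem}

The proof is in the Appendix. The individual $P_z$ may be indefinite, and this
yields a two-volume bound in the symmetrized distance for an arbitrary law.

\begin{corollary}\label{cor:two}
Let $\Bx,\By\in\DZ^{Nd}$ satisfy $\dS(\Bx,\By)>4NL$, and put
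$k_L=2N(3L)^{(2N+1)d}$. Then
\[
\DP\bigl\{\dist(\sigma(\BH_{\BC_L(\Bx)}),\sigma(\BH_{\BC_L(\By)}))\le
\varepsilon\bigr\}\le k_L\,s(4k_L\varepsilon).
\]
\end{corollary}

\begin{proof}
Join two of the $2N$ labelled points $x_i,y_j$ if their distance is at most $2L$.
Each connected component has diameter less than $4NL$. If every component
contained as many $x$'s as $y$'s, we would have $\dS(\Bx,\By)<4NL$. So some
component contains $n_x$ points $x_i$ and $n_y\ne n_x$ points $y_j$. Let $\Lambda$
be the union of the boxes $\Lambda_L(\cdot)$ centred in this component. It is
disjoint from the other boxes. Condition on $V$ outside $\Lambda$ and apply
Theorem~\ref{thm:Wegner} to
$X=\BH_{\BC_L(\Bx)}\otimes1-1\otimes\BH_{\BC_L(\By)}$, for which
$\sum_{z\in\Lambda}P_z=n_x-n_y$.
\end{proof}

The next bound says that resonant sub-cubes are few, at all energies at once.

\begin{corollary}\label{cor:few}
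Let $\BC_L(\Bu)$ carry a bath of dimension $D$. Let $1\le\ell<L$, $\varepsilon>0$,
and let $J\ge1$ be an integer. Put $D_\ell=D(3\ell)^{Nd}$ and
\begin{equation}\label{eq:Z}
Z=N(3L)^{Nd}(3\ell)^dD_\ell\,s\bigl(8(3\ell)^dD_\ell\,\varepsilon\bigr).
\end{equation}
Outside an event of probability at most $(3L)^{Nd}D_\ell Z^J$, the following holds
for every $E\in\DR$. The centres $\Bx$ of the sub-cubes with
$\|\BG_{\BC_\ell(\Bx)}(E)\|>1/\varepsilon$ are covered by $(NJ)^N$ cubes of size
$2\ell$.
\end{corollary}

\begin{proof}
Given $E$, call such centres resonant. Choose resonant centres
$\Bx^{(0)},\Bx^{(1)},\dots$ for as long as possible, requiring each new one to
have a distinguished particle at distance more than $2\ell$ from all particles of
the earlier ones. Suppose that at most $J$ centres are chosen. Then every particle
of every resonant centre is within $2\ell$ of one of at most $NJ$ sites, and the
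covering follows.

Otherwise the cube at $\Bx^{(0)}$ has an eigenvalue $\tau$ within $2\varepsilon$
of the spectrum of each of the cubes at $\Bx^{(1)},\dots,\Bx^{(J)}$. Fix the
centres, the distinguished particles and the index of $\tau$. There are at most
$(3L)^{Nd}D_\ell\,(N(3L)^{Nd})^J$ choices. Let $\Lambda$ be the box of size $\ell$
around the distinguished particle of $\Bx^{(J)}$, and condition on $V$ outside
$\Lambda$. This fixes $\tau$ and the operators of the earlier cubes. In
$\BT_{\BC_\ell(\Bx^{(J)})}-\tau$, the coefficient $P_z$ of $V(z)$ is the number of
particles at $z$, so $\sum_{z\in\Lambda}P_z\ge1$. By Theorem~\ref{thm:Wegner}, the
event for the last cube has conditional probability at most
$(3\ell)^dD_\ell\,s(8(3\ell)^dD_\ell\varepsilon)$. Repeat the argument for
$\Bx^{(J-1)},\dots,\Bx^{(1)}$.
\end{proof}

\subsection{Initial scale estimates}
We use the Combes--Thomas estimate \cite[Theorem~11.2]{K08}. If $H$ is a discrete
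Schr\"odinger operator on $\DZ^\nu$ or on a cube in it, and
$\dist(E,\sigma(H))\ge\delta$ with $0<\delta\le1$, then
\begin{equation}\label{eq:CT}
|(H-E)^{-1}(x,y)|\le2\delta^{-1}\ee^{-\delta|x-y|/(12\nu)}.
\end{equation}
For each of the $d$ basis vectors $e$ of $\DZ^d$, let
$(S_e\BPsi)(\Bx)=\BPsi(x_1+e,\dots,x_n+e)$. These shifts commute with
$\BH_0^{(n)}$.

\begin{lemma}\label{lem:cm}
There is $c_0>0$ such that for all $\BPsi\in\ell^2(\DZ^{nd})$
\[
\langle\BPsi,(\BH_0^{(n)}-E_0^{(n)})\BPsi\rangle\ge
c_0\sum_e\|\BPsi-S_e\BPsi\|^2.
\]
\end{lemma}

\begin{proof}
Write $\BH_0=\BH_0^{(n)}$ and let $E_0^{(n)}-1<E<E_0^{(n)}$. The kernel of
$(\BH_0-E)^{-1}$ is strictly positive, as one sees by expanding in powers of
$\|\BH_0\|-\BH_0$, whose entries are non-negative. By \eqref{eq:CT} the function
\[
\varphi(\Bx)=\sum_{z\in\DZ^d}(\BH_0-E)^{-1}\bigl(\Bx,(z,\dots,z)\bigr)
\]
is finite. It is positive, invariant under each $S_e$, and satisfies
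$(\BH_0-E)\varphi\ge0$. Hence $\varphi(\By)\le C_1\varphi(\Bx)$ for $\By\sim\Bx$,
with $C_1=2nd+2\|\BU\|_\infty+1$. For a finitely supported $\BPsi=\varphi f$,
summation by parts gives
\[
\langle\BPsi,(\BH_0-E)\BPsi\rangle
=\sum_{\{\Bx,\By\}:\,\Bx\sim\By}\varphi(\Bx)\varphi(\By)|f(\Bx)-f(\By)|^2
+\sum_\Bx|f|^2\varphi\,(\BH_0-E)\varphi,
\]
and the last sum is non-negative. Let $\Bx^j$ be obtained from $\Bx$ by moving the
first $j$ particles by $e$. Then
\begin{align*}
\|\BPsi-S_e\BPsi\|^2&=\sum_\Bx\varphi(\Bx)^2|f(\Bx^0)-f(\Bx^n)|^2\\
&\le nC_1^{2n}\sum_\Bx\sum_{j=1}^n\varphi(\Bx^{j-1})\varphi(\Bx^j)
|f(\Bx^{j-1})-f(\Bx^j)|^2.
\end{align*}
After summation over $e$, each edge of $\DZ^{nd}$ appears once. Take
$c_0=(nC_1^{2n})^{-1}$ and let $E\uparrow E_0^{(n)}$.
\end{proof}

\begin{theorem}[initial scale estimate]\label{thm:initial}
There is $w_0$ such that, for any $w'\ge w_0$, the assertion below holds in each
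of the following situations:
\begin{enumerate}[\rm(a)]
\item $\eta>0$ is small enough, depending on $w'$;
\item $\eta=\infty$, and $V$ is replaced by $gV$ with $g$ large enough, depending
on $w'$.
\end{enumerate}
Every cube without bath of size $L\in[w_0,w']$ is $(2L^{-1/3},L/Y)$-tame with
probability at least $1-\exp(-L^{1/16})$.
\end{theorem}

\begin{proof}
(a) Let $\BPsi$ be supported in $\BC=\BC_L(\Bu)$, and put
$\psi(z)=(\sum_{\Bx:x_1=z}|\BPsi(\Bx)|^2)^{1/2}$. Then $\psi$ is supported in
$\Lambda_L(u_1)$ and $\|\psi\|=\|\BPsi\|$. By Lemma~\ref{lem:cm}, the triangle
inequality and $V\ge0$,
\begin{equation}\label{eq:reduce}
\langle\BPsi,\BT_\BC\BPsi\rangle\ge
c_0\sum_{z,e}|\psi(z+e)-\psi(z)|^2+\sum_zV(z)\psi(z)^2.
\end{equation}
Since $\mu$ has no atom, there is $v>0$ with $\mu([v,\infty))\ge3/4$. Cover
$\Lambda_L(u_1)$ by at most $(3L)^d$ disjoint blocks of side
$k=\lceil L^{1/8}\rceil$. By Hoeffding's inequality, outside an event of
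probability $(3L)^d\ee^{-k^d/8}\le\exp(-L^{1/16})$, we have $V\ge v$ on at least
half of the sites of each block.

Let $\bar\psi$ be the mean of $\psi$ on one block, and take the sums below over
that block and its internal edges. The Poincar\'e inequality gives
$\sum|\psi-\bar\psi|^2\le k^2\sum|\nabla\psi|^2$. Comparing $\bar\psi$ with $\psi$
on the sites where $V\ge v$ gives
$k^d\bar\psi^2\le4v^{-1}\sum V\psi^2+4\sum|\psi-\bar\psi|^2$. Therefore
\[
\sum\psi^2\le5k^2\sum|\nabla\psi|^2+4v^{-1}\sum V\psi^2.
\]
Together with \eqref{eq:reduce}, this yields $\BT_\BC\ge2cL^{-1/4}$. Take
$\eta\le c(w')^{-1/4}$. For large $L$, the bound \eqref{eq:CT} with
$\delta=cL^{-1/4}$ shows that $\BC$ is $(E,2L^{-1/3})$-regular for every
$E\le\eta$.

(b) The modulus of continuity is now $s(\cdot/g)$. Apply Corollary~\ref{cor:few}
with $\ell=J=1$ and $\varepsilon=g^{1/2}$. The exceptional probability tends to
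zero as $g\to\infty$. For large $g$, a cube of size $1$ with
$\|\BG(E)\|\le g^{-1/2}$ is $(E,1)$-regular. Lemma~\ref{lem:descent} with $m=1$,
$\rho=2$, $M=N^N$ and $\lambda=L/Y$ then shows that $\BC$ is $(1/2,L/Y)$-tame,
provided $L$ is large.
\end{proof}

\section{Multi-scale induction}\label{sec:induction}

We work in situation (a) of Theorem~\ref{thm:initial}. The threshold $\eta$ will be
decreased finitely many times.

\subsection{Fully and partially interactive cubes}

\begin{definition}[PI, FI]
Let $R\ge\ell$. The cube $\BC_\ell(\Bx)$ is \emph{$R$-partially interactive}
($R$-PI) if there is a non-empty proper subset $\CJ\subset\{1,\dots,n\}$ such that
$|x_i-x_j|>R+2\ell$ for all $i\in\CJ$, $j\notin\CJ$. Otherwise it is
\emph{$R$-fully interactive} ($R$-FI).
\end{definition}

For an $R$-FI cube, $\max_{i,j}|x_i-x_j|\le3(n-1)R$. Hence two $R$-FI cubes whose
centres are more than $6NR$ apart have disjoint projections, and their operators
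are independent.

An $R$-PI cube is a product $\BC=\BC'\times\BC''$ of cubes with $n'$ and $n''$
particles, and $\dist(\Pi\BC',\Pi\BC'')>R$. We can write
\begin{equation}\label{eq:split}
\BH_\BC-E_0^{(n)}=(\BH_{\BC'}-E_0^{(n')})\otimes1+1\otimes K+W,\qquad
K=\BH_{\BC''}+E_0^{(n')}-E_0^{(n)},
\end{equation}
where $W$ is multiplication by the interaction between the two groups. By
\eqref{eq:subadd} and the separation of the groups,
\begin{equation}\label{eq:KW}
K\ge0,\qquad\|W\|\le N^2\sup_{|z|>R}|\Phi(z)|.
\end{equation}
Once we condition on $V$ in $\Pi\BC''$, the operator $\BT_\BC$ is therefore the
operator of the cube $\BC'$ with a bath on $\ell^2(\BC'')\otimes\CH$. We call this
the \emph{view from $\BC'$}. The view from $\BC''$ is defined in the same way.

\begin{lemma}\label{lem:views}
Let $2\Gamma_\ell\le\ee^{m\ell/2}$. If both views of an $R$-PI cube of size $\ell$
are $(m,\lambda)$-tame, then the cube is $(m/2,\lambda)$-tame.
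\end{lemma}

\begin{proof}
The cube and its two views have the same resolvent. Every edge of $\partial\BC$
consists of an edge of $\partial\BC'$ and a point of $\BC''$, or the other way
round. The corresponding block of $\BG_\BC$ is a sub-block of a boundary block of
the relevant view. So if both views are $(E,m)$-regular, the boundary sum for
$\BC$ is at most $(|\BC'|+|\BC''|)\ee^{-m(\ell+1)}$.
\end{proof}

A weakly coupled bath can be attached to a tame cube, whatever its dimension.

\begin{lemma}\label{lem:attach}
Let $2\Gamma_\ell\le\ee^{m\ell/2}$. Suppose that the operator of a cube of size
$\ell$ has the form $\BT=\BT'\otimes1+1\otimes K+W$, where $\BT'$ is the operator
of the same cube with another bath, $K\ge0$, and
$\|W\|\le\frac12\ee^{-2\lambda-m(\ell+1)}$ with $\lambda\ge0$. If the cube is
$(m,\lambda+1)$-tame for $\BT'$, then it is $(m/2,\lambda)$-tame for $\BT$.
\end{lemma}

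\begin{proof}
Let $E\le\eta$, and suppose that $\BG=(\BT-E)^{-1}$ has norm at most $\ee^\lambda$.
Then $\BG_0=(\BT-W-E)^{-1}$ exists, $\|\BG_0\|\le2\ee^\lambda$, and
$\|\BG-\BG_0\|\le\ee^{-m(\ell+1)}$. The operator $\BG_0$ is the direct sum of the
resolvents $(\BT'-(E-\tau))^{-1}$ over the eigenvalues $\tau$ of $K$, and
$E-\tau\le\eta$. By tameness, each boundary block of $\BG_0$ has norm at most
$\ee^{-m(\ell+1)}$. The boundary sum for $\BG$ is thus at most
$2\Gamma_\ell\ee^{-m(\ell+1)}$.
\end{proof}

\subsection{The scale step}
For $0<m\le1/2$ put $m_L=m+L^{-1/3}$.

\begin{theorem}\label{thm:step}
Let $L$ be larger than a constant depending only on $N$ and $d$, and let
$8\le\ell\le R\le\sqrt L$. Let $\BC=\BC_L(\Bu)$ carry a bath of dimension $D$.
Suppose that, for some $\lambda$ and $p_0$,
\begin{enumerate}[\rm(i)]
\item each sub-cube of size $\ell$ is $(m_\ell,\lambda)$-tame with probability at
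least $1-\ee^{-1}(3L)^{-Nd}$;
\item for $R$-PI sub-cubes this probability is at least $1-p_0$;
\item the number $Z$ in \eqref{eq:Z}, with $\varepsilon=\ee^{-\lambda}$, satisfies
$DZ\le\ee^{-1}$.
\end{enumerate}
Then $\BC$ is $(m_L,2\sqrt L)$-tame with probability at least
$1-(3L)^{Nd}p_0-\exp(-L^{1/(10N)})$.
\end{theorem}

\begin{proof}
Put $J=\lfloor L^{1/(8N)}/N\rfloor$ and $\rho=6NR$. We discard three events.
\begin{itemize}
\item Some PI sub-cube is not $(m_\ell,\lambda)$-tame. This has probability at most
$(3L)^{Nd}p_0$.
\item There are $J+1$ FI sub-cubes that are not $(m_\ell,\lambda)$-tame and whose
centres are at mutual distances greater than $\rho$. By independence and (i), this
has probability at most $\ee^{-J-1}$.
\item The exceptional event of Corollary~\ref{cor:few} occurs. By (iii), this has
probability at most $(3L)^{2Nd}\ee^{-J}$.
\end{itemize}
The last two bounds add up to less than $\exp(-L^{1/(10N)})$.

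For $E\le\eta$, an $(E,m_\ell)$-singular sub-cube is either not tame or has
resolvent norm above $\ee^\lambda$. So outside these events the singular centres
are covered by $M=J+(NJ)^N\le2L^{1/8}$ cubes of size $\rho$. If
$\|\BG_\BC(E)\|\le\ee^{2\sqrt L}$, Lemma~\ref{lem:descent} shows that $\BC$ is
$(E,m_\ell-C_NL^{-3/8})$-regular. This suffices, because
$m_\ell-m_L\ge L^{-1/6}-L^{-1/3}$.
\end{proof}

\subsection{Rapidly decaying interactions}

\begin{theorem}\label{thm:H2}
Assume \Htwo. There are $m,\zeta,\eta>0$ such that, for $n\le N$ and large $L$,
every $n$-particle cube of size $L$ without bath is $(m,2\sqrt L)$-tame with
probability at least $1-\exp(-L^\zeta)$.
\end{theorem}

\begin{proof}
We use induction on $n$. Let $m_0\le\min(1,a/2)$, $\zeta_0\le1/16$ and $\eta$ be
constants that work for fewer than $n$ particles. For $n=1$ they are arbitrary,
since there are no PI cubes. Put $R=\ell^{1/\kappa}$. In an $R$-PI cube,
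\eqref{eq:KW} gives $\|W\|\le C\ee^{-a\ell}$. Apply Lemma~\ref{lem:attach} with
$\lambda=\sqrt\ell$ to both views, and then Lemma~\ref{lem:views}. For large
$\ell$, the cube is $(m_0/4,\sqrt\ell)$-tame with probability at least
$1-2\exp(-\ell^{\zeta_0})$.

Put $\alpha=2/\kappa$ and $\zeta=\min(\zeta_0/(2\alpha),1/(20N))$. Take a large
integer $w$ and $m=(w+1)^{-\alpha/3}$. We show by induction on $L\ge w$ that cubes
of size $L$ are $(m_L,2\sqrt L)$-tame with probability at least
$1-\exp(-L^\zeta)$. For $L\le(w+1)^\alpha$ this follows from
Theorem~\ref{thm:initial}, after decreasing $\eta$. For larger $L$, apply
Theorem~\ref{thm:step} with $\ell=\lfloor L^{1/\alpha}\rfloor$ and
$\lambda=\sqrt\ell$. Condition (i) follows from the claim at scale $\ell$.
Condition (ii) holds with $p_0=2\exp(-\ell^{\zeta_0})$, since $m_\ell\le m_0/4$.
Condition (iii) holds because
\[
Z\le C\ell^{(\alpha+1)Nd+d-A/2}
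\]
and the exponent is negative by \Htwo. The resulting probability of failure is
less than $\exp(-L^\zeta)$.
\end{proof}

\subsection{Slowly decaying interactions}
In this subsection we assume \Hone. We first run the MSA in the presence of a given
bath. The conclusion allows a resolvent norm exponential in $L$, which is what we
need in order to attach a further bath later.

\begin{lemma}\label{lem:MSA}
Let $\alpha\ge1$, $\theta\in(0,1]$ and a rate $h$ be given, and put
$R(\ell)=\exp(\alpha(\ln\ell)^{1/\kappa})$. There are $w_*$ and a rate $h'$ with
the following property. Let $w\ge w_*$ be an integer, let $w^{-1/3}\le m\le1/2$ and
$L\ge Yw$, and let $\BC=\BC_L(\Bu)$ carry a bath with $\ln D\le b\theta w/6$.
Suppose that each sub-cube of size $\ell=w$, and each $R(\ell)$-PI sub-cube of size
$\ell\in[w,L]$, is $(2m,\theta\ell)$-tame with probability at least
$1-2\ee^{-h(\ell)}$. Then $\BC$ is $(m/2,mL/Y)$-tame with probability at least
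$1-\ee^{-h'(L)}$.
\end{lemma}

\begin{proof}
Put $L_0=w$, $L_{k+1}=\lceil R(L_k)^2\rceil$, $\lambda_0=\theta w$, and
$\lambda_k=\sqrt{L_k}$ for $k\ge1$. For large $w$,
\[
\max(\theta w,\sqrt{L_k})\le\lambda_k\le\theta L_k,\qquad m\le m_{L_k}\le2m.
\]
Let $\ell=L_k\le L'\le YL_{k+1}$. Then
\begin{equation}\label{eq:jump}
\ln L'\le3\alpha(\ln\ell)^{1/\kappa}.
\end{equation}
Hence, for a given rate $\tilde h$ and large $w$, any fixed power of $L'$ is
negligible against $\ee^{\tilde h(\ell)/2}$, and $\tilde h(\ell)/4$ is bounded
below by another rate evaluated at $L'$. If $\kappa=1$, the new rate is again a
power. Next consider \eqref{eq:Z} for the sizes $\ell,L'$ and
$\varepsilon=\ee^{-\lambda_k}$. H\"older continuity and $\ln D\le b\lambda_k/6$ give
\begin{equation}\label{eq:Zsmall}
DZ\le C(L')^CD^3\ee^{-b\lambda_k}\le C(L')^C\ee^{-b\sqrt\ell/2}.
\end{equation}

By \eqref{eq:jump} there is a rate $h_1$ such that, for large $w$ and all $k$,
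\[
2\ee^{-h(w)}\le\ee^{-h_1(w)},\qquad
2(3L_{k+1})^{Nd}\ee^{-h(L_k)}+\exp(-L_{k+1}^{1/(10N)})\le\ee^{-h_1(L_{k+1})}.
\]
We claim that each sub-cube of $\BC$ of size $L_k$ is $(m_{L_k},\lambda_k)$-tame
with probability at least $1-\ee^{-h_1(L_k)}$. For $k=0$ this is assumed. The step
from $k$ to $k+1$ is Theorem~\ref{thm:step} with $\ell=L_k$, $R=R(L_k)$ and
$\lambda=\lambda_k$. Condition (i) follows from the claim for $k$ and
\eqref{eq:jump}. Condition (ii) is assumed, with $p_0=2\ee^{-h(L_k)}$. Condition
(iii) follows from \eqref{eq:Zsmall}.

Finally choose $k$ with $YL_k\le L<YL_{k+1}$, and put $\ell=L_k$. Discard the event
that some sub-cube of size $\ell$ is not $(m,\lambda_k)$-tame. Discard also the
exceptional event of Corollary~\ref{cor:few} with $J=1$ and
$\varepsilon=\ee^{-\lambda_k}$. By \eqref{eq:jump} and \eqref{eq:Zsmall}, their
total probability is at most $\ee^{-h'(L)}$ for a suitable rate $h'$. Outside these
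events, Lemma~\ref{lem:descent} applies at every $E\le\eta$ with
$\|\BG_\BC(E)\|\le\ee^{mL/Y}$, with $M=N^N$, $\rho=2\ell$ and $\lambda=mL/Y$. Here
$\lambda\ge L^{2/3}/Y\ge\ln\Gamma_L$. The mass decreases by at most
$18(N^N+1)m/Y=m/2$.
\end{proof}

We now describe the baths produced by repeated splitting. The label $i$ marks a
bath created by splitting a group of $i$ particles. The exponents
$q_2,\dots,q_N>0$ will be chosen in Theorem~\ref{thm:H1}.

\begin{definition}[nested bath]
Let $1\le n\le j\le N$. An \emph{$(n,j)$-bath} on an $n$-particle cube $\BC$ of
size $L$ is a bath of the form
\[
\CH=\bigotimes_{i\in S}\CH_i,\qquad B(\Bx)=\sum_{i\in S}\bigl(K_i+W_i(\Bx)\bigr),
\qquad S\subset\{n+1,\dots,j\},
\]
with the following properties. The operator $K_i\ge0$ acts on $\CH_i$ only. The
self-adjoint operator $W_i(\Bx)$ acts only on the factors $\CH_k$ with $k\le i$.
There are numbers $\ell_i\ge\max(L,3)$, non-decreasing in $i$, such that
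\[
\dim\CH_i\le(3\ell_i)^{Nd},\qquad\|W_i(\Bx)\|\le\ell_i^{-q_i}.
\]
We put $\ell_*=\max_{i\in S}\ell_i$. If $S=\emptyset$, there is no bath and we put
$\ell_*=3$.
\end{definition}

The restriction of an $(n,j)$-bath to a sub-cube is again an $(n,j)$-bath. The
property to be proved is the following.

\medskip\noindent
$\mathbf{(T.}n,j\mathbf{)}$\ \emph{There are $m,\theta,\eta,Q>0$ and a rate $h$
such that every $n$-particle cube of size $L\ge Q\ln\ell_*$ with an $(n,j)$-bath is
$(m,\theta L)$-tame with probability at least $1-\ee^{-h(L)}$.}
\medskip

This property is preserved when any $q_i$ is increased. Finitely many such
properties hold with common constants and a common rate.

\begin{theorem}\label{thm:H1}
Assume \Hone. The exponents $q_2,\dots,q_N$ can be chosen so that
$\mathbf{(T.}n,j\mathbf{)}$ holds for all $1\le n\le j\le N$.
\end{theorem}

\begin{proof}
We treat $j=1,\dots,N$ in turn and, for each $j$, the values $n=1,\dots,j$ in turn.
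The exponent $q_j$ may be increased while we treat $(n,j)$ with $n<j$. It is fixed
before we treat $(j,j)$. In particular, if $n\ge2$, then $q_n$ is already fixed
when we come to $(n,j)$. Let $m_0\le1$, $\theta_0\le1/Y$, $\eta$, $Q_0$ and $h_0$
be common to all the properties proved before $(n,j)$. At the first step they are
arbitrary. Choose $\alpha\ge1$ with $a\alpha^\kappa\ge q_n+1$, or $\alpha=1$ if
$n=1$, and define $R(\ell)$ as in Lemma~\ref{lem:MSA}.

\smallskip
\emph{Step 1: PI cubes.} Let $\BC'\times\BC''$ be an $R(\ell)$-PI cube of size
$\ell$ with an $(n,j)$-bath, where $\ell$ is large and $\ell\ge Q_0\ln\ell_*$.
Condition on $V$ in $\Pi\BC''$. We claim that the view from $\BC'$ has an
$(n',j)$-bath with label set $S\cup\{n\}$. Take $\CH_n=\ell^2(\BC'')$ and
$\ell_n=\ell$, and let $K_n$ and $W_n$ be the operators $K$ and $W$ of
\eqref{eq:split}. By \eqref{eq:KW}, $K_n\ge0$ and
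\[
\|W_n\|\le C\ee^{-a(\ln R(\ell))^\kappa}=C\ell^{-a\alpha^\kappa}\le\ell^{-q_n}.
\]
An old coupling $W_i$ becomes $\bigoplus_{\Bx''\in\BC''}W_i(\Bx',\Bx'')$, which has
the same norm bound. It now acts also on $\CH_n$, and this is allowed because
$n<i$. Moreover $\ell_n\le\ell_i$. This proves the claim.

Since $\ell\ge Q_0\ln\max(\ell,\ell_*)$, property $\mathbf{(T.}n',j\mathbf{)}$
applies to this view. The same holds for the view from $\BC''$. By
Lemma~\ref{lem:views}, the PI cube is $(m_0/2,\theta_0\ell)$-tame with probability
at least $1-2\ee^{-h_0(\ell)}$.

\smallskip
\emph{Step 2: the case $n<j$.} If $j\notin S$, then $\mathbf{(T.}n,j-1\mathbf{)}$
applies. So let $j\in S$, in which case $\ell_*=\ell_j$. Put
\[
w=\lceil Q_1\ln\ell_j\rceil,\qquad Q=Y(Q_1+1),
\]
where $Q_1\ge Q_0$ is a large constant, and increase $q_j$ so that
$q_j\ge4(Q_1+1)$. Then $\|W_j\|\le\ee^{-4w}$. Consider a cube of size
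$L\ge Q\ln\ell_j$, so that $L\ge Yw$.

On each sub-cube of size $w$ we have $\BT=\BT'\otimes1+1\otimes K_j+W_j$, where
$\BT'$ has an $(n,j-1)$-bath. Indeed, no other term acts on $\CH_j$. By
$\mathbf{(T.}n,j-1\mathbf{)}$, the sub-cube is $(m_0,\theta_0w)$-tame for $\BT'$
with probability at least $1-\ee^{-h_0(w)}$. By Lemma~\ref{lem:attach} it is then
$(m_0/2,\theta_0w/2)$-tame for $\BT$. Furthermore, for large $Q_1$,
\[
\ln D\le N^2d\ln(3\ell_j)\le b\theta_0w/12.
\]
Together with Step~1, this verifies the hypotheses of Lemma~\ref{lem:MSA} with
$m=m_0/4$, $\theta=\theta_0/2$ and $h=h_0$. The lemma gives
$\mathbf{(T.}n,j\mathbf{)}$. Note that $\alpha$, $w_*$ and $Q_1$ were chosen before
$q_j$ was increased, and that increasing $q_j$ does not affect the constants
already obtained.

\smallskip
\emph{Step 3: the case $n=j$.} There is no bath, so $D=1$. Take
$\theta=\theta_0$ and a rate $h$ with $h(\ell)\le\min(h_0(\ell),\ell^{1/16})$ for
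$\ell\ge3$. Fix an integer $w\ge\max(w_*,w_0)$ so large that Step~1 applies for
$\ell\ge w$ and that $m=w^{-1/3}$ satisfies $2m\le m_0/2$. After decreasing $\eta$,
Theorem~\ref{thm:initial} provides the hypothesis of Lemma~\ref{lem:MSA} at scale
$w$. The lemma gives $\mathbf{(T.}j,j\mathbf{)}$ with $Q=Yw$.
\end{proof}

\subsection{Conclusion}

\begin{theorem}\label{thm:DS}
Assume \Hone\ or \Htwo. There are $m,\eta>0$ such that the following holds for
large $L$ and all $\Bx,\By\in\DZ^{Nd}$ with $\dS(\Bx,\By)>4NL$. Outside an event of
probability $\pi(L)$, for every $E\le\eta$ at least one of the cubes $\BC_L(\Bx)$,
$\BC_L(\By)$ without bath is $(E,m)$-regular. Here $\pi(L)\le\ee^{-h(L)}$ for some
rate $h$ under \Hone, and $\pi(L)\le CL^{-p}$ under \Htwo.
\end{theorem}

\begin{proof}
By $\mathbf{(T.}N,N\mathbf{)}$ or Theorem~\ref{thm:H2}, both cubes are
$(m,\sqrt L)$-tame outside an event of probability $2\ee^{-h(L)}$ or
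$2\exp(-L^\zeta)$, respectively. If both are tame and both are singular at the same
$E\le\eta$, their spectra are within $2\ee^{-\sqrt L}$ of each other. By
Corollary~\ref{cor:two}, this has probability at most $CL^C\ee^{-b\sqrt L}$ under
\Hone, and at most $CL^{(2N+1)d-A/2}$ under \Htwo.
\end{proof}

\section{Proof of the results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:edge}}
Since $V\ge0$, we have $\BH^{(n)}\ge E_0^{(n)}$. Since $0\in\supp\mu$, almost
surely there is, for every $k$, a box of side $k$ in $\DZ^d$ on which $V\le1/k$. A
finitely supported approximate eigenfunction of $\BH_0^{(n)}$ can be moved into
these boxes by the shifts $S_e$, which commute with $\BH_0^{(n)}$. By Weyl's
criterion, $\sigma(\BH_0^{(n)})\subset\sigma(\BH^{(n)})$ almost surely.

Use the coordinates $x_1,x_2-x_1,\dots,x_n-x_1$ and take the Fourier transform in
$x_1$. This decomposes $\BH_0^{(n)}$ into bounded operators $\BH_0(k)$,
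$k\in[-\pi,\pi]^d$, which are norm-continuous in $k$. The shift $S_e$ becomes
multiplication by $\ee^{ik\cdot e}$. The function $E(k)=\inf\sigma(\BH_0(k))$ is
continuous, takes its values in $\sigma(\BH_0^{(n)})$, and has minimum $E_0^{(n)}$.
Lemma~\ref{lem:cm} gives $E(k)\ge E_0^{(n)}+c_0\sum_e|1-\ee^{ik\cdot e}|^2$. So the
range of $E(k)$ contains $[E_0^{(n)},E_0^{(n)}+4dc_0]$.

If $\Phi\ge0$, then \eqref{eq:subadd} gives $0\le E_0^{(n)}\le nE_0^{(1)}=0$.\qed

\subsection{Proof of Theorem \ref{thm:exp}}
Take $m,\eta$ from Theorem~\ref{thm:DS} and put $E^*=E_0^{(N)}+\eta$. For $\Bx,\By$
with $\dS(\Bx,\By)$ large, let $L=\lfloor\dS(\Bx,\By)/(5N)\rfloor$. Let
$\Omega_{\Bx,\By}$ be the event that the conclusion of Theorem~\ref{thm:DS} holds
for $\Bx,\By,L$. We first show that
\begin{equation}\label{eq:Q}
Q_I(\Bx,\By)\le2\Gamma_L\ee^{-mL}\qquad\text{on }\Omega_{\Bx,\By}.
\end{equation}
The complex measures $\nu_\Bz(F)=\langle\delta_\Bz,\BP_F\delta_\By\rangle$ have
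total variation at most $1$, and $Q_I(\Bx,\By)=|\nu_\Bx|(I)$. Let $\BPsi_E(\Bz)$ be
the density of $\nu_\Bz$ with respect to the finite measure
$\nu=\sum_\Bz2^{-|\Bz|}|\nu_\Bz|$. For bounded Borel sets $F$,
\[
\sum_{\Bz'}\BH^{(N)}(\Bz,\Bz')\,\nu_{\Bz'}(F)=\int_FE\,\nu_\Bz(dE).
\]
Hence $\BH^{(N)}\BPsi_E=E\BPsi_E$ pointwise, for $\nu$-almost every $E$. Let $I'$
be the set of $E\in I$ for which $\BC_L(\Bx)$ is $(E-E_0^{(N)},m)$-regular. For
almost every such $E$, formula \eqref{eq:Poisson} gives
$|\BPsi_E(\Bx)|\le\ee^{-mL}\sum_{(\Bz,\Bz')\in\partial\BC_L(\Bx)}|\BPsi_E(\Bz')|$.
Integration yields $|\nu_\Bx|(I')\le\Gamma_L\ee^{-mL}$. On $I\setminus I'$ the cube
$\BC_L(\By)$ is regular. Exchanging $\Bx$ and $\By$ only conjugates the measure, so
the same bound holds there. This proves \eqref{eq:Q}.

Since $\dS(\Bx,\By)\ge|\Bx|-|\By|$ and $p>Nd$, the probabilities of the complements
of $\Omega_{\Bx,\By}$ are summable in $\Bx$. By the Borel--Cantelli lemma, almost
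surely, for every $\By$ the event $\Omega_{\Bx,\By}$ occurs for all but finitely
many $\Bx$. Fix such an $\omega$. By \eqref{eq:Q},
$\sum_\Bx Q_I(\Bx,\By)^2<\infty$. Therefore
$\sup_t\|\mathbf 1_{|\Bx|>r}\ee^{-it\BH^{(N)}}\BP_I\delta_\By\|\to0$ as
$r\to\infty$. By the RAGE theorem, each $\BP_I\delta_\By$ lies in the pure point
subspace, so the spectrum in $I$ is pure point.

Let $\BPsi$ be a normalized eigenfunction with eigenvalue in $I$, and choose $\By$
with $\BPsi(\By)\ne0$. If $\BC_L(\By)$ is regular at this energy, then
$|\BPsi(\By)|\le\ee^{-mL}$ by \eqref{eq:Poisson}. This is false for large $L$.
Hence, for large $|\Bx|$, the cube $\BC_L(\Bx)$ is regular, and
\[
|\BPsi(\Bx)|\le\ee^{-m(L+1)}\le\ee^{-m(|\Bx|-|\By|)/(5N)}.
\]
The theorem follows with $m_*=m/(5N)$.\qed

\subsection{Proof of Theorem \ref{thm:dyn}}
Since $Q_I\le1$, the bound \eqref{eq:Q} gives
$\DE\,Q_I(\Bx,\By)\le2\Gamma_L\ee^{-mL}+\pi(L)$ with
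$L=\lfloor\dS(\Bx,\By)/(5N)\rfloor$. This proves (i), with a smaller rate, and
(ii). The left side of \eqref{eq:moments} is at most
$\sum_{\By\in\mathbf K}\sum_\Bx|\Bx|^t\,\DE\,Q_I(\Bx,\By)$, which is finite in the
stated ranges of $t$.\qed

\subsection{Proof of Theorem \ref{thm:strong}}
For $g\ge1$ the potential $gV$ is non-negative, and its modulus of continuity is at
most $s$. Apart from Theorem~\ref{thm:initial}, these are the only properties of
the law used in Section~\ref{sec:induction}. We may therefore take $\eta=\infty$
there and use situation (b) of Theorem~\ref{thm:initial}. At each of the finitely
many places where $\eta$ was decreased, we raise the lower bound on $g$ instead.
All other constants are independent of $g$. Thus Theorem~\ref{thm:DS} holds with
$\eta=\infty$, and the two preceding proofs apply with
$I=[E_0^{(N)},\infty)$.\qed

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:descent}}
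Fix $\Bz$ with $|\Bz-\Bu|=L$ and a unit vector $\xi\in\CH$. Put
\[
\BPsi=\BG_\BC(E)(\delta_\Bz\otimes\xi),\qquad
F(r)=\max_{|\Bx-\Bu|\le r}\|\BPsi(\Bx)\|\quad(0\le r\le L).
\]
The function $F$ is non-decreasing, and $F(L)\le\ee^\lambda$. Let $r<L$ and let
$\chi$ be the indicator function of $\BC_r(\Bu)$. Then
$\chi\BPsi=\BG_\BC(E)[\BT_\BC,\chi]\BPsi$. The commutator involves only the edges
of $\partial\BC_r(\Bu)$, and $\Gamma_L\le\ee^\lambda$. Hence
\begin{equation}\label{eq:cut}
F(r)\le\ee^{2\lambda}\max_{r\le|\Bx-\Bu|\le r+1}\|\BPsi(\Bx)\|.
\end{equation}

Put $t=\ell+1$. Call an integer $r\in[0,L-t]$ \emph{free} if the sphere
$|\Bx-\Bu|=r$ meets none of the $M$ covering cubes. There are at least
$L+1-t-M(2\rho+1)$ free radii, and they form at most $M+1$ intervals. If
$|\Bx-\Bu|$ is free, then $\BC_\ell(\Bx)$ is regular and does not contain $\Bz$. By
\eqref{eq:Poisson},
\begin{equation}\label{eq:onestep}
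\|\BPsi(\Bx)\|\le\ee^{-mt}\max_{|\Bx'-\Bx|\le t}\|\BPsi(\Bx')\|.
\end{equation}

Let $k=\lfloor2\lambda/m\rfloor+1$, so that $\ee^{2\lambda-mk}<1$. We claim that
every interval $[r_1,r_2]$ of free radii satisfies
\begin{equation}\label{eq:band}
F(r_1)\le\ee^{-m(r_2-r_1-2k-t)}F(r_2).
\end{equation}
This follows from monotonicity if $r_2-r_1<2k+t$. Otherwise put $r=r_1+k$. Start
from a point at radius $r$ or $r+1$, and iterate \eqref{eq:onestep} until the
radius leaves $[r_1,r_2-t]$. If it never leaves, $\BPsi$ vanishes at the starting
point. An exit on the inner side takes at least $k/t$ steps, and an exit on the
outer side takes at least $(r_2-t-r)/t$ steps. So \eqref{eq:cut} gives
\[
F(r)\le\ee^{2\lambda}\max\bigl\{\ee^{-mk}F(r),\ \ee^{-m(r_2-t-r)}F(r_2)\bigr\}.
\]
The first alternative forces $F(r)=0$, and the second gives \eqref{eq:band}.

Apply \eqref{eq:band} to the maximal free intervals in turn, and use monotonicity
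between them. We obtain
\[
\|\BPsi(\Bu)\|\le\ee^\lambda
\exp\bigl(-m[L+1-t-M(2\rho+1)-(M+1)(2k+t+1)]\bigr).
\]
Take the supremum over $\xi$ and sum over $\partial\BC$, which costs one more factor
$\ee^\lambda$. Since $2mk\le4\lambda+2m$ and $2\le t\le\rho$, the boundary sum is
at most
\[
\exp\bigl(-m(L+1)+(M+1)(6\lambda+m(3\rho+4))\bigr)\le\ee^{-m'(L+1)}.
\]
This proves the lemma.\qed

\subsection{Proof of Theorem \ref{thm:Wegner}}
Regard $X$ as a function of the variables $v_z=V(z)$, $z\in\Lambda$, and put
$f=\det(X-i\varepsilon)$ and $P=\sum_zP_z$. The polynomial $f$ has degree at most
$k$ and has no zeros with all $v_z$ real. Let $(\tau_j,\phi_j)$ be the eigenvalues
and orthonormal eigenvectors of $X$. Then
\[
\operatorname{Im}\sum_{z\in\Lambda}\frac{\partial_zf}{f}
=\operatorname{Im}\Tr\bigl[(X-i\varepsilon)^{-1}P\bigr]
=\sum_j\frac{\varepsilon\,\langle\phi_j,P\phi_j\rangle}{\tau_j^2+\varepsilon^2}.
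\]
All terms on the right have the same sign. If some $|\tau_j|\le\varepsilon$, the
sum has modulus at least $1/(2\varepsilon)$. In that case
$|\partial_zf/f|\ge1/(2\varepsilon|\Lambda|)$ for some $z\in\Lambda$.

Fix $z$ and condition on the other variables. Then $f$ is a non-zero polynomial in
$v_z$ with at most $k$ complex roots $r_j$, and
$\partial_zf/f=\sum_j(v_z-r_j)^{-1}$. The lower bound forces
$|v_z-r_j|\le2\varepsilon|\Lambda|k$ for some $j$. So $v_z$ lies in one of at most
$k$ intervals of length $4\varepsilon|\Lambda|k$, which do not depend on $v_z$.
This has conditional probability at most $k\,s(4|\Lambda|k\varepsilon)$. Summing
over $z$ completes the proof.\qed

\begin{thebibliography}{99}
\bibitem{AW09} M.~Aizenman and S.~Warzel, \emph{Localization bounds for
multiparticle systems}, Comm. Math. Phys. \textbf{290} (2009), 903--934.
\bibitem{BM20} B.~Bringmann and D.~Mendelson, \emph{An eigensystem approach to
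Anderson localization for multi-particle systems}, arXiv:2010.03669.
\bibitem{C14a} V.~Chulaevsky, \emph{Efficient localization bounds in a continuous
multi-particle Anderson model with long-range interaction}, arXiv:1407.4671.
\bibitem{C14b} V.~Chulaevsky, \emph{Exponential decay of eigenfunctions in a
continuous multi-particle Anderson model with sub-exponentially decaying
interaction}, arXiv:1408.4646.
\bibitem{CS09a} V.~Chulaevsky and Y.~Suhov, \emph{Eigenfunctions in a two-particle
Anderson tight binding model}, Comm. Math. Phys. \textbf{289} (2009), 701--723.
\bibitem{CS09b} V.~Chulaevsky and Y.~Suhov, \emph{Multi-particle Anderson
localisation: induction on the number of particles}, Math. Phys. Anal. Geom.
\textbf{12} (2009), 117--139.
\bibitem{CS14} V.~Chulaevsky and Y.~Suhov, \emph{Multi-scale Analysis for Random
Quantum Systems with Interaction}, Birkh\"auser, 2014.
\bibitem{CS17} V.~Chulaevsky and Y.~Suhov, \emph{Efficient Anderson localization
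bounds for large multi-particle systems}, J. Spectr. Theory \textbf{7} (2017),
269--320.
\bibitem{DK89} H.~von Dreifus and A.~Klein, \emph{A new proof of localization in
the Anderson tight binding model}, Comm. Math. Phys. \textbf{124} (1989), 285--299.
\bibitem{E12} T.~Ekanga, \emph{Localization in the multi-particle tight-binding
Anderson model at low energy}, arXiv:1201.2339.
\bibitem{FW15} M.~Fauser and S.~Warzel, \emph{Multiparticle localization for
disordered systems on continuous space via the fractional moment method}, Rev.
Math. Phys. \textbf{27} (2015); arXiv:1402.5832.
\bibitem{GK01} F.~Germinet and A.~Klein, \emph{Bootstrap multiscale analysis and
localization in random media}, Comm. Math. Phys. \textbf{222} (2001), 415--448.
\bibitem{K08} W.~Kirsch, \emph{An invitation to random Schr\"odinger operators},
Panor. Synth\`eses \textbf{25}, Soc. Math. France, 2008, 1--119.
\bibitem{KW06} W.~Kirsch and S.~Warzel, \emph{Anderson localization and Lifshits
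tails for random surface potentials}, J. Funct. Anal. \textbf{230} (2006),
222--250.
\bibitem{KN13} A.~Klein and S.~T.~Nguyen, \emph{The bootstrap multiscale analysis
for the multi-particle Anderson model}, J. Stat. Phys. \textbf{151} (2013),
938--973.
\bibitem{LLZ26} L.~Li, S.~Liu and L.~Zhang, \emph{Localization near the edge for
the lattice Anderson-Bernoulli model on general dimension}, arXiv:2609.30209.
\end{thebibliography}
\end{document}
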